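\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\title{Følner functions, spectral profiles and the Liouville property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}

\theoremstyle{definition}
\newtheorem*{convention}{Convention}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ques}[theorem]{Question}

\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Fol}{\textup{F\o l}}
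\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inv}{^{-1}}

\begin{document}

\maketitle

\begin{abstract}
We study how small the Følner function of a finitely generated group must be in order to force the Liouville property. The expected threshold is $\exp(r^2)$. Cheeger's inequalities give nothing beyond $\exp(r)$, which is the smallest Følner function that a group of exponential growth can have.

We show that the bound $\exp(r^{\sqrt5-1})$ is sufficient for all groups. For groups of $\LL^1$ compression exponent one, we reach every exponent smaller than $2$. For arbitrary groups, the exponents between $\sqrt5-1$ and $2$ are left open.

The first result comes from a new inequality between the isoperimetric and spectral profiles of an amenable group, which improves on Cheeger's whenever the Følner function is $\exp(o(r^2))$. It implies for instance that on every group with exponential Følner function, the random walk has speed $O(n^{7/8})$ and return probability at least $\exp(-Cn^{3/7})$.
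\end{abstract}

\tableofcontents

\section{Introduction}

A probability measure $\mu$ on a group $\Gamma$ has the \emph{Liouville property} if all bounded $\mu$-harmonic functions on $\Gamma$ are constant. Let us call a finitely generated group \emph{Liouville} if this holds for every symmetric measure which has a finite second moment and whose support generates the group. Groups of subexponential growth are Liouville, and Liouville groups are amenable. Kaimanovich and Vershik showed that lamplighter groups over $\Z^3$ are amenable but not Liouville \cite{KV}. This leads to the problem of finding a quantitative form of amenability which does imply the Liouville property.

There are two standard ways of quantifying amenability. Fix a finite symmetric generating set $S$ of $\Gamma$. A non-empty finite set $A\subseteq\Gamma$ is \emph{$r$-Følner} if $|As\setminus A|\leq |A|/r$ for all $s\in S$, and the \emph{Følner function} is
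\[
\Fol_1(r)=\min\{|A|\colon A\text{ is $r$-Følner}\}.
\]
Writing $(\rho(g)f)(x)=f(xg)$, its $\ell^2$ analogue is
\[
\Fol_2(r)=\min\left\{|\supp f|\colon f\neq0,\ \norm{\rho(s)f-f}_2\leq \norm f_2/r\text{ for all }s\in S\right\}.
\]
The first function encodes the isoperimetric profile. The second encodes the spectral profile, which governs the return probability of the random walk. We write $f\preccurlyeq g$ if $f(r)\leq Cg(Cr)$ for some $C$ and all large $r$. In this notation, Cheeger's inequalities read
\begin{equation}\label{eq:cheeger}
\Fol_1(r)\preccurlyeq\Fol_2(r)\preccurlyeq\Fol_1(r^2).
\end{equation}

For the spectral profile, the critical exponent in our problem is known. By the work of Saloff-Coste and Zheng \cite{SZ}, sharpened by Peres and Zheng \cite{PZ}, a group satisfying $\Fol_2(r)\preccurlyeq\exp(r^b)$ for some $b<2$ is Liouville. In the other direction, Kotowski and Virág constructed a non-Liouville group whose return probability is at least $\exp(-n^{1/2+o(1)})$ \cite{KoV}. Both Følner functions of their group are at most $\exp(r^{2+o(1)})$. This paper is about the corresponding question for Følner sets.

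\begin{ques}\label{qu:main}
Assume that $\Fol_1(r)\preccurlyeq\exp(r^a)$ for some $a<2$. Is $\Gamma$ Liouville?
\end{ques}

The answer is positive for the groups where the first inequality in \eqref{eq:cheeger} is an equivalence, a relation considered by Pittet and Saloff-Coste \cite{PS} and by Coulhon \cite{Cou}. For an arbitrary group, the only tool we are aware of is the second inequality in \eqref{eq:cheeger}. Together with \cite{SZ}, it covers the exponents $a<1$. But then $\Gamma$ has subexponential growth \cite{CS}, so nothing is gained. The same inequality reaches the endpoint $a=1$ by a soft argument (Proposition \ref{prop:walk}), with no rate for the entropy, and it covers no exponent $a>1$.

We answer Question \ref{qu:main} for all groups when $a\leq\sqrt5-1\approx1.236$, and for all $a<2$ under an embedding assumption. We do not settle it in full.

\subsection{Comparing the two Følner functions}

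Our first result is an upper bound on $\Fol_2$ which holds for every amenable group.

\begin{thmintro}[see Thm.~\ref{thm:comparison}]\label{thmi:comparison}
For every infinite finitely generated amenable group,
\[
\Fol_2(r)\preccurlyeq\Fol_1\Big(r\sqrt{\log\Fol_1(r)}\Big).
\]
\end{thmintro}

The argument of $\Fol_1$ on the right is $o(r^2)$ exactly when $\log\Fol_1(r)=o(r^2)$. So this improves on \eqref{eq:cheeger} in the whole range of Question \ref{qu:main}: an exponent $a$ for $\Fol_1$ now yields the exponent $a+a^2/2$ for $\Fol_2$, instead of $2a$. Note that every $a\geq1$ occurs as the exponent of the Følner function of some group \cite{BZ}.

\subsection{Applications to random walks}

\paragraph{The Liouville property.}
Solving $a+a^2/2\leq2$, we get the following criterion.

\begin{thmintro}[see Thm.~\ref{thm:liouville}]\label{thmi:liouville}
Every finitely generated group satisfying $\Fol_1(r)\preccurlyeq\exp(r^{\sqrt5-1})$ is Liouville.
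\end{thmintro}

\paragraph{Entropy, speed and return probability.}
The criterion comes with quantitative estimates. We state them here for exponential Følner functions. Let $(X_n)$ be the random walk driven by $\mu$, let $H(X_n)$ be its entropy at time $n$, and let $|\cdot|$ be the word length.

\begin{thmintro}[see Thm.~\ref{thm:exponents}]\label{thmi:exponents}
Assume that $\Fol_1(r)\preccurlyeq\exp(r)$, and let $\mu$ be a symmetric probability measure with finite generating support. There is $C>0$ such that for all $n\geq1$,
\[
H(X_n)\leq Cn^{3/4},\qquad \E|X_n|\leq Cn^{7/8},\qquad \mu^{*2n}(e)\geq\exp(-Cn^{3/7}).
\]
\end{thmintro}

For comparison, \eqref{eq:cheeger} leads to the exponents $1$, $1$ and $1/2$. For the lamplighter group over $\Z$, the true exponents are $1/2$, $1/2$ and $1/3$.

\paragraph{Measure equivalence.}
Delabie, Koivisto, Le Maître and Tessera proved that the spectral profile is monotonous under $\LL^2$ measure equivalence couplings, and that the Følner function can be controlled under much weaker integrability assumptions \cite{DKLT}. Theorem \ref{thmi:liouville} therefore applies to couplings which are not even integrable.

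\begin{corintro}[see Cor.~\ref{cor:ME}]\label{cori:ME}
Let $\Lambda$ be a polycyclic group, the lamplighter group $\Z/2\Z\wr\Z$, or $\Z\wr\Z$. Assume that there is an $(\LL^p,\LL^0)$ measure equivalence coupling from a finitely generated group $\Gamma$ to $\Lambda$, with $p>(1+\sqrt5)/4\approx0.809$. Then $\Gamma$ is Liouville.
\end{corintro}

\subsection{Drift in \texorpdfstring{$\LL^1$}{L1} and the exponent 2}

The expected threshold does appear when the displacement of the walk is measured in a space with walls, or more generally by a conditionally negative definite function.

\begin{thmintro}[see Thm.~\ref{thm:drift}]\label{thmi:drift}
Let $\Gamma$ be an infinite finitely generated amenable group, and let $\mu$ be a symmetric probability measure with generating support and finite second moment. There is $C>0$ such that every conditionally negative definite function $\psi$ with $\psi(g)\leq|g|$ satisfies, for all $n\geq9$,
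\[
\E\,\psi(X_n)\leq C\sqrt{n\log\Fol_1(\sqrt n)}.
\]
\end{thmintro}

This is sharp up to a logarithmic factor for $\Z$, $\Z\wr\Z$ and $\Z/2\Z\wr\Z^2$ (see Section \ref{sec:optimal}). Recall that the \emph{$\LL^1$ compression exponent} of $\Gamma$ is the supremum of the $\alpha\in[0,1]$ for which there are a Lipschitz map $\theta\colon\Gamma\to\LL^1$ and $c>0$ such that
\begin{equation}\label{eq:compression}
\norm{\theta(x)-\theta(y)}_1\geq c|x\inv y|^\alpha-c\inv\quad\text{for all }x,y\in\Gamma.
\end{equation}

\begin{corintro}[see Cor.~\ref{cor:compression}]\label{cori:compression}
Question \ref{qu:main} has a positive answer for every group of $\LL^1$ compression exponent one.
\end{corintro}

\subsection{Plan of the paper}

Section \ref{sec:prelim} collects the classical results that we use. Section \ref{sec:fixed} contains the main argument, which produces almost fixed points for affine actions out of a single Følner set. In Section \ref{sec:comparison} we apply it to the regular representation and obtain Theorem \ref{thmi:comparison}. Theorems \ref{thmi:liouville} and \ref{thmi:exponents} and Corollary \ref{cori:ME} are deduced in Section \ref{sec:walks}. Section \ref{sec:drift} deals with the drift in $\LL^1$ and with the limits of the method.

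\section{Preliminaries}\label{sec:prelim}

\begin{convention}
From now on, $\Gamma$ is an infinite amenable group with a finite symmetric generating set $S$ not containing $e$. Our statements about random walks are obvious for finite groups. We set
\[
\kappa=3+\sqrt{2|S|}.
\]
Hilbert spaces are real. The diameter of a finite set $A\subseteq\Gamma$ is $\max\{|a\inv a'|\colon a,a'\in A\}$. A probability measure $\mu$ on $\Gamma$ is \textbf{admissible} if it is symmetric, its support generates $\Gamma$, and
\[
\sigma^2=\sum_g\mu(g)|g|^2<\infty.
\]
We denote by $X_n$ the product of $n$ independent elements of law $\mu$.
\end{convention}

Since $\Gamma$ is infinite, no finite non-empty set is invariant under $S$. Hence every $r$-Følner set has at least $r$ elements. In particular, if $A$ is $r$-Følner with $r\geq3$, then $\log|A|\geq1$ and $\diam A\geq1$.

\subsection{The Carne--Varopoulos bound}

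\begin{theorem}[\cite{Car,Var}]\label{thm:carne}
Let $K$ be a symmetric Markov kernel on a countable set, and let $d$ be the graph distance in which $x$ and $y$ are adjacent when $K(x,y)>0$. Then for all $n\geq1$ and all $x,y$,
\[
K^n(x,y)\leq2\exp\left(-\frac{d(x,y)^2}{2n}\right).
\]
\end{theorem}

The graph need not be connected: both sides vanish when $d(x,y)=\infty$.

\subsection{The entropy criterion}

An admissible measure has finite entropy. Its asymptotic entropy is $h=\lim_nH(X_n)/n$.

\begin{theorem}[\cite{Der,KV}]\label{thm:entropy}
An admissible measure $\mu$ has the Liouville property if and only if $h=0$. Moreover, $-\frac1n\log\mu^{*n}(X_n)$ converges almost surely to $h$.
\end{theorem}

We shall use this in the following form.

\begin{corollary}\label{cor:shannon}
Let $n_k\to\infty$, and let $B_k\subseteq\Gamma$ be finite sets with $\inf_k\mu^{*n_k}(B_k)>0$. Then $h\leq\liminf_k\frac{1}{n_k}\log|B_k|$.
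\end{corollary}

\begin{proof}
For every $\eps>0$, the previous theorem gives $\mu^{*n_k}(B_k)\leq|B_k|e^{-(h-\eps)n_k}+o(1)$.
\end{proof}

\subsection{Affine actions}

A function $\psi$ on $\Gamma$ is conditionally negative definite if and only if $\psi(g)=\norm{g\cdot v-v}^2$ for some action of $\Gamma$ by affine isometries on a Hilbert space $\Hil$ and some $v\in\Hil$ \cite[Sec.~2.10]{BHV}. The next lemma is the equivariant form of the Markov type $2$ inequality of Ball \cite{Ball}, see also \cite{NP}. We include its proof.

\begin{lemma}\label{lem:type}
Let $\Gamma$ act on $\Hil$ by affine isometries, and let $\mu$ be admissible. For all $w\in\Hil$ and $n\geq1$,
\[
\E\norm{X_n\cdot w-w}^2\leq n\,\E\norm{X_1\cdot w-w}^2.
\]
\end{lemma}

\begin{proof}
Let $\pi$ be the linear part of the action and $b(g)=g\cdot w-w$, so that $b(gg')=b(g)+\pi(g)b(g')$. Put $m=\E\,b(X_1)$ and $P=\E\,\pi(X_1)$. Then $P$ is a self-adjoint contraction and $\E\,b(X_n)=\sum_{i<n}P^im$. Since $\pi(g)\inv b(g)=-b(g\inv)$ and $X_n\inv$ has the same law as $X_n$, we get
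\[
\E\norm{b(X_{n+1})}^2=\E\norm{b(X_n)}^2+\E\norm{b(X_1)}^2-2\Big\la\sum_{i<n}P^im,m\Big\ra.
\]
The polynomial $\sum_{i<n}x^i$ is non-negative on $[-1,1]$, so the last inner product is non-negative. The lemma follows by induction.
\end{proof}

\section{Almost fixed points from reflected walks}\label{sec:fixed}

The aim of this section is the following proposition. For $r\geq3$ and an $r$-Følner set $A$, we let
\[
D(A,r)=\min\left\{\diam A,\ 3r\sqrt{\log|A|}\right\}\geq1.
\]

\begin{proposition}\label{prop:fixed}
Let $\Gamma$ act on a Hilbert space $\Hil$ by affine isometries. Let $v\in\Hil$ and $L>0$ be such that
\begin{equation}\label{eq:sqrt}
\norm{g\cdot v-v}^2\leq L|g|\quad\text{for all }g\in\Gamma.
\end{equation}
Let $r\geq3$, let $A$ be an $r$-Følner set, and put $\delta=\sqrt{L\,D(A,r)}$. Then there is $w\in\Hil$ such that
\[
\norm{w-v}\leq\delta\quad\text{and}\quad\norm{s\cdot w-w}\leq\frac{\kappa\delta}r\quad\text{for all }s\in S.
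\]
\end{proposition}

\subsection{Overview of the proof}

In Ledoux's proof of Buser's inequality \cite{Led}, one smooths an indicator function by the heat flow for a time $r^2$, and a curvature assumption guarantees that little mass has moved. On a group, the amount of mass that moves is bounded in terms of the speed of the random walk. This is of no help here, as the speed is one of the things we want to estimate.

We use instead the walk reflected at the boundary of $A$. It has only $|A|$ positions available, so by the Carne--Varopoulos bound it travels a distance $O(r\sqrt{\log|A|})$ in time $r^2$, however fast the unrestricted walk may be. Smoothing the orbit map of $v$ by this walk produces a map on $A$ which has small energy and stays close to the orbit map, but is no longer equivariant. We recover a single point by averaging over $A$. The boundary of $A$ has weight $1/r$ in this average, so it costs $1/r$ in norm and only $1/r^2$ in energy, which is what we can afford.

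Averaging over Følner sets is a classical way to produce almost fixed points, see \cite{CTV}. The smoothing estimate below is a version of Ball's Markov cotype inequality for Hilbert spaces \cite{Ball}.

\subsection{The reflected walk}

Fix $r$ and $A$ as in the proposition, and let $T=\lceil r^2\rceil$. For distinct $a,a'\in A$, set
\[
K(a,a')=\begin{cases}\dfrac1{2|S|}&\text{if }a\inv a'\in S,\\[2mm]0&\text{otherwise,}\end{cases}
\]
and define $K(a,a)$ so that every row has sum one. The matrix $K$ is symmetric and stochastic, and its diagonal entries are at least $1/2$. So its spectrum lies in $[0,1]$.

\begin{lemma}\label{lem:displacement}
For every $a\in A$ we have $\sum_{a'\in A}K^T(a,a')\,|a\inv a'|\leq D(A,r)$.
\end{lemma}

\begin{proof}
The bound by the diameter is clear. The graph distance associated with $K$ dominates the word distance. By Theorem \ref{thm:carne}, the set of $a'\in A$ with $|a\inv a'|^2>t$ therefore has mass at most $2|A|e^{-t/2T}$ for $K^T(a,\cdot)$. Integrating over $t$,
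\[
\sum_{a'\in A}K^T(a,a')\,|a\inv a'|^2\leq\int_0^\infty\min\left\{1,2|A|e^{-t/2T}\right\}dt=2T\big(\log(2|A|)+1\big).
\]
Since $\log|A|\geq1$ and $T\leq\frac{10}9r^2$, this is at most $6T\log|A|\leq9r^2\log|A|$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

It will be important that this holds for every starting point, including those on the boundary of $A$.

\begin{lemma}\label{lem:smoothing}
Let $\phi\colon A\to\Hil$, and let $u(a)=\sum_{a'}K^T(a,a')\phi(a')$. Then
\[
\sum_{a,a'\in A}K(a,a')\norm{u(a)-u(a')}^2\leq\frac1T\sum_{a,a'\in A}K^T(a,a')\norm{\phi(a)-\phi(a')}^2.
\]
\end{lemma}

\begin{proof}
View $K$ as a self-adjoint operator on $\ell^2(A,\Hil)$. The left-hand side is $2\la K^{2T}(1-K)\phi,\phi\ra$, and the right-hand side is $\frac2T\la(1-K^T)\phi,\phi\ra$. It remains to note that for $x\in[0,1]$,
\[
1-x^T=(1-x)(1+x+\dots+x^{T-1})\geq T(1-x)x^{2T}.\qedhere
\]
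\end{proof}

\subsection{Averaging over the Følner set}

\begin{proof}[Proof of Proposition \ref{prop:fixed}]
Let $\phi(a)=a\cdot v$ for $a\in A$, and let $u$ be as in Lemma \ref{lem:smoothing}. By \eqref{eq:sqrt} we have $\norm{\phi(a)-\phi(a')}^2\leq L|a\inv a'|$. Lemma \ref{lem:displacement} then gives
\begin{equation}\label{eq:delta}
\sum_{a'\in A}K^T(a,a')\norm{\phi(a)-\phi(a')}^2\leq\delta^2\quad\text{for every }a\in A.
\end{equation}
By convexity, $\norm{u(a)-a\cdot v}\leq\delta$. Define
\[
w_a=a\inv\cdot u(a)\quad\text{and}\quad w=\frac1{|A|}\sum_{a\in A}w_a.
\]
Each $w_a$ is within distance $\delta$ of $v$, and hence so is $w$.

Now fix $s\in S$, and let $A_s=\{a\in A\colon as\in A\}$. As $A$ is $r$-Følner, $|A\setminus A_s|\leq|A|/r$. Extend the injection $a\mapsto as$ from $A_s$ to $A$ to a permutation $\tau$ of $A$. Affine maps preserve barycenters, so
\begin{equation}\label{eq:difference}
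s\cdot w-w=\frac1{|A|}\sum_{a\in A}\big(s\cdot w_{\tau(a)}-w_a\big).
\end{equation}
We bound separately the terms indexed by $A_s$ and the others.

If $a\in A_s$, then $s\cdot w_{\tau(a)}=a\inv\cdot u(as)$, so the corresponding term has norm $\norm{u(as)-u(a)}$. By Lemma \ref{lem:smoothing} and \eqref{eq:delta},
\[
\frac1{2|S|}\sum_{a\in A_s}\norm{u(as)-u(a)}^2\leq\frac{|A|\delta^2}T\leq\frac{|A|\delta^2}{r^2}.
\]
By the Cauchy--Schwarz inequality, these terms contribute at most $\sqrt{2|S|}\,\delta/r$ to the norm of \eqref{eq:difference}.

If $a\notin A_s$, we use the triangle inequality and the fact that $L\leq\delta^2$:
\[
\norm{s\cdot w_{\tau(a)}-w_a}\leq\norm{w_{\tau(a)}-v}+\norm{s\cdot v-v}+\norm{v-w_a}\leq2\delta+\sqrt L\leq3\delta.
\]
These terms contribute at most $3\delta/r$. Adding the two contributions gives $\norm{s\cdot w-w}\leq\kappa\delta/r$.
\end{proof}

\section{Comparison of the Følner functions}\label{sec:comparison}

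The indicator function of a Følner set satisfies \eqref{eq:sqrt} in the regular representation. We can thus use a small Følner set to smooth a larger one. For $r\geq3$, let
\[
\Phi(r)=\Fol_1\Big(r\sqrt{\log\Fol_1(r)}\Big).
\]
The following statement contains Theorem \ref{thmi:comparison}.

\begin{theorem}\label{thm:comparison}
Let $r\geq3$ and let $A$ be an $r$-Følner set. Then
\[
\Fol_2(r/\kappa)\leq2\,\Fol_1\big(32D(A,r)\big).
\]
In particular, $\Fol_2(r)\leq2\,\Phi(96\kappa r)$ for all $r\geq1$.
\end{theorem}

\begin{proof}
Let $R=32D(A,r)$, let $F$ be an $R$-Følner set of minimal size, and let $v=1_F\in\ell^2(\Gamma)$. For $s\in S$ we have $\norm{\rho(s)v-v}_1\leq2|F|/R$. The function $\rho(g)v-v$ takes values in $\{-1,0,1\}$, so for all $g\in\Gamma$,
\[
\norm{\rho(g)v-v}_2^2=\norm{\rho(g)v-v}_1\leq\frac{2|F|}R|g|.
\]
We apply Proposition \ref{prop:fixed} with $L=2|F|/R$, for which $\delta=\frac14\sqrt{|F|}$. Let $w\in\ell^2(\Gamma)$ be the resulting vector, and put $f=\max\{w-\frac12,0\}$.

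The map $t\mapsto\max\{t-\frac12,0\}$ is $1$-Lipschitz, and it sends $v$ to $v/2$. Hence
\[
\norm f_2\geq\tfrac12\norm v_2-\norm{w-v}_2\geq2\delta-\delta=\delta,
\]
and for all $s\in S$,
\[
\norm{\rho(s)f-f}_2\leq\norm{\rho(s)w-w}_2\leq\frac{\kappa\delta}r\leq\frac\kappa r\norm f_2.
\]
At a point of $\supp f\setminus F$ we have $w-v>1/2$, so there are at most $4\delta^2=|F|/4$ such points. Therefore $|\supp f|\leq2|F|$, which proves the first inequality.

If $A$ has minimal size, then $32D(A,r)\leq96r\sqrt{\log\Fol_1(r)}$. As $\Fol_1$ is non-decreasing, we get $\Fol_2(r/\kappa)\leq2\Phi(96r)$. The second inequality follows on replacing $r$ by $\kappa r$.
\end{proof}

\section{Applications to random walks}\label{sec:walks}

\subsection{From the spectral profile to the random walk}

The fact that the spectral profile controls the entropy is due to Saloff-Coste and Zheng \cite{SZ} and Peres and Zheng \cite{PZ}. Its relation to the return probability is classical \cite{Cou}. We prove the versions that we need, since they include the critical exponent and require no regularity of the profile.

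\begin{proposition}\label{prop:walk}
Let $\mu$ be admissible.
\begin{enumerate}[(i)]
\item If $\liminf_{r\to\infty}r^{-2}\log\Fol_2(r)<\infty$, then $\mu$ has the Liouville property.
\item For all $r\geq\sigma$ and $n\geq1$, we have $\mu^{*2n}(e)\geq\Fol_2(r)^{-2}\exp(-2n\sigma^2/r^2)$.
\item If $\mu$ has finite support, there is $C>0$ such that $H(X_n)\leq8\log\Fol_2(2\sigma\sqrt n)+C$ for all $n\geq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $r\geq\sigma$, and let $f$ be a function of norm one realizing $\Fol_2(r)$. Set $B_r=(\supp f)\inv(\supp f)$. This set is symmetric, contains $e$, and has at most $\Fol_2(r)^2$ elements. The operator $P=\sum_g\mu(g)\rho(g)$ is a self-adjoint contraction, and
\[
1-\la Pf,f\ra=\frac12\sum_g\mu(g)\norm{\rho(g)f-f}_2^2\leq\frac{\sigma^2}{2r^2}.
\]
The coefficient $\la\rho(g)f,f\ra$ is at most $1$ and vanishes outside $B_r$, so $\mu^{*n}(B_r)\geq\la P^nf,f\ra$. Since $1-x^n\leq n(1-x)$ on $[-1,1]$, we deduce that
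\begin{equation}\label{eq:short}
\mu^{*n}(B_r)\geq1-\frac{n\sigma^2}{2r^2}.
\end{equation}
Jensen's inequality for the spectral measure of $f$ also gives
\begin{equation}\label{eq:long}
\mu^{*2n}(B_r)\geq\left(1-\frac{\sigma^2}{2r^2}\right)^{2n}\geq\exp\left(-\frac{2n\sigma^2}{r^2}\right).
\end{equation}

For (i), choose $M$ and $r_k\to\infty$ such that $\log\Fol_2(r_k)\leq Mr_k^2$. Fix $t>0$ and let $n_k=2\lceil tr_k^2\rceil$. By \eqref{eq:long}, the numbers $\mu^{*n_k}(B_{r_k})$ are bounded away from zero. Corollary \ref{cor:shannon} yields $h\leq M/t$. Since $t$ is arbitrary, $h=0$.

Item (ii) follows from \eqref{eq:long}, because $\mu^{*2n}$ attains its maximum at $e$.

For (iii), take $r=2\sigma\sqrt n$ and $B=B_r$. By \eqref{eq:short}, $\mu^{*k}(B)\geq7/8$ for all $k\leq n$. Let $t_0=0$, and let $t_{j+1}$ be the first time $k>t_j$ such that $X_{t_j}\inv X_k\notin B^2$. If $t_1\leq n$ and $X_{t_1}\inv X_n\in B$, then $X_n\notin B$. By the strong Markov property, $\frac78\Prob(t_1\leq n)\leq\frac18$. Therefore $N=\max\{j\colon t_j\leq n\}$ satisfies $\Prob(N\geq j)\leq7^{-j}$. In particular $\E N\leq1$, and so $H(N)\leq\log4$. Letting $\Sigma=\supp\mu\cup\{e\}$, we have $X_n\in(B^2\Sigma)^{N+1}$. Conditioning on $N$, we obtain
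\[
H(X_n)\leq H(N)+(\E N+1)\log\big(|B|^2|\Sigma|\big)\leq8\log\Fol_2(r)+2\log|\Sigma|+\log4.\qedhere
\]
\end{proof}

\subsection{Criteria for the Liouville property}

Theorem \ref{thmi:liouville} is the second item below. The third item shows that a larger exponent is allowed when the diameters of the Følner sets are controlled.

\begin{theorem}\label{thm:liouville}
Each of the following conditions implies that $\Gamma$ is Liouville:
\begin{enumerate}[(i)]
\item $\liminf_{r\to\infty}r^{-2}\log\Phi(r)<\infty$;
\item $\Fol_1(r)\preccurlyeq\exp(r^{\sqrt5-1})$;
\item there is $C>0$ such that for all large $r$, some $r$-Følner set has diameter at most $Cr^{\sqrt2}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Under (i), Theorem \ref{thm:comparison} shows that the assumption of Proposition \ref{prop:walk}(i) holds, and we are done.

If $\Fol_1(r)\preccurlyeq\exp(r^a)$ with $a>0$, then
\begin{equation}\label{eq:exponent}
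\log\Phi(r)=O\big(r^{a+a^2/2}\big).
\end{equation}
For $a=\sqrt5-1$ we have $a+a^2/2=2$. So (ii) implies (i).

Under (iii), we have $\log\Fol_1(r)=O(r^{\sqrt2})$, because balls grow at most exponentially. Since $D(A,r)\leq\diam A$, the first inequality of Theorem \ref{thm:comparison} gives
\[
\log\Fol_2(r/\kappa)\leq\log2+\log\Fol_1\big(32Cr^{\sqrt2}\big)=O(r^2).
\]
We conclude again by Proposition \ref{prop:walk}(i).
\end{proof}

\subsection{Entropy, speed and return probability}

Theorem \ref{thmi:exponents} is the case $a=1$ of the following result.

\begin{theorem}\label{thm:exponents}
Assume that $\Fol_1(r)\preccurlyeq\exp(r^a)$ with $a>0$, and let $b=a+a^2/2$. For every finitely supported admissible measure $\mu$, there is $C>0$ such that for all $n\geq1$,
\[
H(X_n)\leq Cn^{b/2},\qquad\E|X_n|\leq Cn^{1/2+b/4},\qquad\mu^{*2n}(e)\geq\exp\big(-Cn^{b/(b+2)}\big).
\]
\end{theorem}

\begin{proof}
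By Theorem \ref{thm:comparison} and \eqref{eq:exponent}, we have $\log\Fol_2(r)=O(r^b)$. The first estimate then follows from Proposition \ref{prop:walk}(iii). The third follows from Proposition \ref{prop:walk}(ii) with $r=\sigma n^{1/(b+2)}$.

For the second, let $\ell$ be the maximal length of an element of $\supp\mu$. Theorem \ref{thm:carne} gives
\[
|X_n|^2\leq2\ell^2n\big(\log2-\log\mu^{*n}(X_n)\big).
\]
Taking expectations, we get $(\E|X_n|)^2\leq2\ell^2n(\log2+H(X_n))=O(n^{1+b/2})$.
\end{proof}

\subsection{Measure equivalence}

A measure equivalence coupling from $\Gamma$ to a finitely generated group $\Lambda$, with a chosen $\Lambda$-fundamental domain $Y$, comes with a cocycle $c\colon\Gamma\times Y\to\Lambda$. The coupling is called $(\LL^p,\LL^0)$ when $\int_Y|c(g,y)|^p\,dy<\infty$ for every $g\in\Gamma$. We use the following monotonicity theorem.

\begin{theorem}[{\cite[Cor.~2]{DKLT}}]\label{thm:DKLT}
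Let $0<p\leq1$. If there is an $(\LL^p,\LL^0)$ measure equivalence coupling from a finitely generated group $\Gamma$ to a finitely generated group $\Lambda$, then their Følner functions satisfy $\Fol_{1,\Gamma}(r^p)\preccurlyeq\Fol_{1,\Lambda}(r)$.
\end{theorem}

In particular $\Gamma$ is amenable as soon as $\Lambda$ is, so our convention is no restriction in the next statement.

\begin{corollary}\label{cor:ME}
Assume that $\Fol_{1,\Lambda}(r)\leq\exp(r^{1+o(1)})$, and that there is an $(\LL^p,\LL^0)$ measure equivalence coupling from $\Gamma$ to $\Lambda$ with $p>(1+\sqrt5)/4$. Then $\Gamma$ is Liouville.
\end{corollary}

\begin{proof}
As $Y$ has finite measure, we may assume that $p\leq1$. By Theorem \ref{thm:DKLT}, $\Fol_{1,\Gamma}(r)\leq\exp(r^{1/p+o(1)})$. Since $1/p<\sqrt5-1$, Theorem \ref{thm:liouville} applies.
\end{proof}

The Følner function is at most exponential for polycyclic groups \cite{Pit}. It is equivalent to $\exp(r)$ for $\Z/2\Z\wr\Z$ and to $\exp(r\log r)$ for $\Z\wr\Z$ \cite{Er1}. Corollary \ref{cori:ME} follows.

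\section{Drift in \texorpdfstring{$\LL^1$}{L1}}\label{sec:drift}

\subsection{Conditionally negative definite functions}

In this section we only need one Følner set at a time. This is why no loss occurs in the exponent, and why assumptions along a subsequence are enough.

\begin{theorem}\label{thm:drift}
Let $\mu$ be admissible. Let $\psi$ be a conditionally negative definite function on $\Gamma$, and let $L>0$ be such that $\psi(g)\leq L|g|$ for all $g$. Then for all $n\geq9$,
\[
\E\,\psi(X_n)\leq3(2+\kappa\sigma)^2L\sqrt{n\log\Fol_1(\sqrt n)}.
\]
\end{theorem}

\begin{proof}
Write $\psi(g)=\norm{g\cdot v-v}^2$ for an affine isometric action. Apply Proposition \ref{prop:fixed} with $r=\sqrt n$ and an $r$-Følner set of minimal size, so that $\delta^2\leq3L\sqrt{n\log\Fol_1(\sqrt n)}$. The resulting point $w$ satisfies $\norm{g\cdot w-w}\leq|g|\kappa\delta/\sqrt n$ for all $g\in\Gamma$. By Lemma \ref{lem:type},
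\[
\E\norm{X_n\cdot w-w}^2\leq\kappa^2\sigma^2\delta^2.
\]
On the other hand, $\sqrt{\psi(X_n)}\leq2\delta+\norm{X_n\cdot w-w}$. Minkowski's inequality now gives $\E\,\psi(X_n)\leq(2+\kappa\sigma)^2\delta^2$.
\end{proof}

\subsection{Groups with large compression}

\begin{corollary}\label{cor:compression}
Let $1/2<\alpha\leq1$. Assume that there is a Lipschitz map $\theta\colon\Gamma\to\LL^1$ satisfying \eqref{eq:compression} for some $c>0$, and that
\[
\liminf_{r\to\infty}\frac{\log\Fol_1(r)}{r^{4\alpha-2}}=0.
\]
Then $\Gamma$ is Liouville.
\end{corollary}

\begin{proof}
We use Gromov's averaging trick (see \cite{CTV}). Fix a right-invariant mean on $\Gamma$, and let $\psi(g)$ be the mean of the bounded function $x\mapsto\norm{\theta(xg)-\theta(x)}_1$. By invariance, $\psi(g\inv g')$ is the mean of $x\mapsto\norm{\theta(xg')-\theta(xg)}_1$. The distance of $\LL^1$ is a conditionally negative definite kernel, so $\psi$ is conditionally negative definite. Moreover, if $\theta$ is $L$-Lipschitz, then
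\[
c|g|^\alpha-c\inv\leq\psi(g)\leq L|g|.
\]

Let $\mu$ be admissible. Choose $r_k\to\infty$ such that $\log\Fol_1(r_k)=o(r_k^{4\alpha-2})$, and let $n_k=\lfloor r_k^2\rfloor$. By Theorem \ref{thm:drift}, $\E|X_{n_k}|^\alpha=o(n_k^\alpha)$. So for every $\eps>0$, the probability that $|X_{n_k}|\leq\eps n_k$ tends to one. Corollary \ref{cor:shannon} gives $h\leq\eps\log(|S|+1)$, and hence $h=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cori:compression}]
Given $0<a<2$, apply Corollary \ref{cor:compression} with any $\alpha$ such that $(2+a)/4<\alpha<1$.
\end{proof}

\subsection{How far can the method go?}\label{sec:optimal}

Let us test Theorem \ref{thm:drift} on three examples, with simple random walk. In each of them $\psi$ is the displacement function of an isometric action on an $\ell^1$ space, so it is conditionally negative definite. For the two wreath products, the Følner functions are computed in \cite{Er1} and the drift in \cite{Er2}.
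\begin{itemize}
\item On $\Z$, let $\psi$ be the absolute value. Then $\E\,\psi(X_n)$ has order $\sqrt n$, and our bound is $\sqrt{n\log n}$.
\item On $\Z\wr\Z$, let $\psi$ be the $\ell^1$ norm of the lamp configuration. Then $\E\,\psi(X_n)$ has order $n^{3/4}$, and our bound is $n^{3/4}\sqrt{\log n}$.
\item On $\Z/2\Z\wr\Z^2$, let $\psi$ be the number of lit lamps. Then $\E\,\psi(X_n)$ has order $n/\log n$, and our bound is $n$.
\end{itemize}
It follows that the quantity $r\sqrt{\log|A|}$ in Proposition \ref{prop:fixed} cannot be improved by any power of $r$ or of $\log|A|$. The loss in Theorem \ref{thmi:liouville} occurs in Section \ref{sec:comparison}, where we only consider test functions which are close to the indicator function of a given Følner set. We do not know how to avoid it, and Question \ref{qu:main} remains open for arbitrary groups when $\sqrt5-1<a<2$.

\end{document}
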